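\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Heis}{Heis}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dist}{dist}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathcal R}
\newcommand{\Cst}{\mathrm C^*}
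\newcommand{\Id}{\mathrm{Id}}
\newcommand{\red}{\mathrm r}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}

\begin{document}
\title[No proper noncommutative Cartan subalgebras]{A simple nuclear
\(\Cst\)-algebra without proper noncommutative Cartan subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a unital, simple, separable, nuclear, infinite-dimensional
\(\Cst\)-algebra whose only noncommutative Cartan subalgebra is the algebra
itself. More generally, it is not the reduced crossed product for a closed
inverse semigroup action on any proper subalgebra. So it has no non-trivial
description by a Fell bundle over a discrete group or a Hausdorff \'etale
groupoid, whatever the unit fibre. The proof combines a rigid trace simplex
with the generalised Sullivan conjecture.
\end{abstract}

\maketitle

\section{Introduction}

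A Cartan subalgebra presents a separable \(\Cst\)-algebra as the reduced
\(\Cst\)-algebra of a twisted Hausdorff \'etale groupoid~\cite{Renault}.
Exel~\cite{Exel} extended this theory to noncommutative subalgebras.
Kwa\'sniewski and Meyer~\cite{KM} then identified Exel's inclusions as the
inclusions \(A\subseteq A\rtimes_\red S\) for closed, purely outer actions of
inverse semigroups by Hilbert bimodules. They also showed that the inclusion
determines the action up to refinement. These results leave open which
\(\Cst\)-algebras can be decomposed in this way. Every \(\Cst\)-algebra is a
noncommutative Cartan subalgebra of itself, so the question is whether it has
a proper one.

The question matters most for simple nuclear \(\Cst\)-algebras, where the
commutative case is already tied to the UCT problem (see \cite{BL,STW}).
There are many positive results. All classifiable \(\Cst\)-algebras have
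Cartan subalgebras~\cite{Li}. So do the AH-algebras treated in~\cite{LiRaad},
R\o rdam's algebra with a finite and an infinite
projection~\cite{KeuppensMartinez}, and Moradi's AH-algebra that is not
isomorphic to its opposite~\cite{Moradi}. In the negative direction, Li and
Renault~\cite{LiRenault} found subhomogeneous algebras and reduced group
\(\Cst\)-algebras without Cartan subalgebras, and \(\mathbb B(\ell^2)\) has
no twisted groupoid model~\cite{BGP}. The closest earlier result is due to
Fern\'andez Quero, Ioana and Tan~\cite{FIT}. They construct a simple
separable \(\Cst\)-algebra that is neither a twisted groupoid
\(\Cst\)-algebra nor a reduced crossed product by an infinite group with a
scalar twist. Their algebra is not nuclear, and the obstruction comes from
its \(\mathrm{II}_1\) factor. This method cannot apply to a nuclear algebra,
whose \(\mathrm{II}_1\) factors are hyperfinite and so have Cartan
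subalgebras.

Our main result (Theorem~\ref{thm:main}) gives a unital, simple, separable,
nuclear, infinite-dimensional \(\Cst\)-algebra~\(B\) with no proper
noncommutative Cartan subalgebra. Pure outerness plays no role: if an inverse
semigroup grading on~\(B\) is preserved by a conditional expectation, then
its unit fibre is~\(B\). This covers finite groups, operator-valued twists
and Fell bundles over Hausdorff \'etale groupoids, with no condition on the
unit fibre. It asks for much more than the absence of commutative Cartan
subalgebras, because a single non-trivial projection, automorphism of finite
order or circle action already produces a grading. In fact, \(\C1\) and~\(B\)
are the only regular subalgebras with a conditional expectation that maps
traces to traces. This is a nuclear \(\Cst\)-algebraic counterpart of the
conjecture in~\cite{FIT} that some separable \(\mathrm{II}_1\) factor has only
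trivial regular subalgebras. Some hypothesis like this is needed, since~\(B\)
does have other regular subalgebras (Proposition~\ref{pro:sharp}).

The proof studies all the hyperfinite factors of~\(B\) at once. A conditional
expectation~\(E\) need not act on them individually, because
\(\tau\circ E\) may differ from~\(\tau\). We design the trace simplex so that
the map \(\tau\mapsto\tau\circ E\) is either the identity or constant on a
distinguished compact set of extreme traces. In both cases, a non-trivial
regular subalgebra gives a continuous field of non-trivial von Neumann
subalgebras over this set. We then exclude such fields topologically. We
first find bundles of matrix algebras without subalgebra bundles, and then
tensor them with infinitely many bundles that come from finite Heisenberg
groups. The generalised Sullivan conjecture, a theorem of Carlsson, Lannes
and Miller, shows that the obstruction survives.

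Several ingredients have a history. Bundles obstruct Cartan subalgebras of
homogeneous algebras in~\cite{LiRenault}. Preserving an obstruction by
enlarging the base space is Villadsen's method~\cite{Villadsen}, which
Toms~\cite{Toms} carried over to uniform trace norms. Our continuous fields
are modelled on Ozawa's \(\mathrm W^*\)-bundles~\cite{Ozawa}. We obtain
simplicity by Goodearl's point evaluations~\cite{Goodearl}, and remove
projections by attaching intervals as in \cite{Elliott,JiangSu}. The way we
make the simplex rigid is inspired by de Groot's rigid
continua~\cite{deGroot}.

Section~\ref{sec:prelim} collects the background.
Section~\ref{sec:traces} studies the action of conditional expectations on
traces, and Section~\ref{sec:bundles} contains the topological obstruction.
Section~\ref{sec:main} constructs~\(B\) and proves the main theorem.
Section~\ref{sec:consequences} discusses its consequences and its limits.

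\section{Preliminaries on gradings, traces and homotopy fixed points}
\label{sec:prelim}

\subsection{Gradings and noncommutative Cartan subalgebras}
\label{sec:gradings}

Let~\(B\) be a unital \(\Cst\)-algebra. A \(\Cst\)-subalgebra~\(A\) is
\emph{regular} if \(1\in A\) and the elements~\(n\) with
\(nAn^*\cup n^*An\subseteq A\), its \emph{normalisers}, span a dense subspace
of~\(B\). It is a \emph{noncommutative Cartan subalgebra} if, in addition,
there is an almost faithful conditional expectation \(B\to A\) and every
\(A\)-bimodule map from an ideal of~\(A\) to~\(B\) takes values in~\(A\).
Almost faithfulness says that the kernel contains no non-zero ideal, so it is
automatic for simple~\(B\).

\begin{definition}[{\cite[Definitions 2.1 and 3.3]{KM}}]
A \emph{grading} of~\(B\) by a unital inverse semigroup~\(S\) is a family of
closed subspaces \((B_t)_{t\in S}\) with dense linear span, such that
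\(B_tB_u\subseteq B_{tu}\), \(B_t^*=B_{t^*}\), and \(B_t\subseteq B_u\) for
\(t\le u\). Its \emph{unit fibre} is \(A=B_1\). A conditional expectation
\(E\colon B\to A\) \emph{preserves} the grading if \(E(B_t)\subseteq B_t\)
for all~\(t\).
\end{definition}

The unit fibre is always regular \cite[Proposition~2.5]{KM}. An inclusion
\(A\subseteq B\) has the form \(A\subseteq A\rtimes_\red S\) for a closed
action if and only if~\(A\) is the unit fibre of a grading preserved by an
almost faithful conditional expectation \cite[Corollary~3.8]{KM}. Every
noncommutative Cartan inclusion has this form \cite[Theorem~4.3]{KM}.

\subsection{Traces and fields of expectations}

Let~\(B\) be unital and separable. Its tracial states form a metrisable
Choquet simplex \(T(B)\), with set of extreme points \(\partial T(B)\). The
cone over a Choquet simplex has the \emph{Riesz refinement property}: if
\(r_1+r_2=s_1+s_2\), then there are~\(c_{ij}\) in the cone with row
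sums~\(r_i\) and column sums~\(s_j\). For \(\tau\in T(B)\), let~\(\pi_\tau\)
be the GNS representation and \(\R_\tau=\pi_\tau(B)''\). This is a factor if
and only if~\(\tau\) is extreme. We write \(\norm{\cdot}_2\) for the Hilbert
space norm defined by a tracial state, \(\Tr\) for the usual trace on a matrix
algebra, and \(\tr\) for the normalised one.

\begin{definition}
A \emph{continuous field of expectations} over \(X\subseteq T(B)\) is a
family \((E_\tau)_{\tau\in X}\) of trace-preserving conditional expectations
of~\(\R_\tau\) onto von Neumann subalgebras, such that
\(\tau\mapsto\tau\bigl(\pi_\tau(c)^*E_\tau(\pi_\tau(b))\bigr)\) is continuous
for all \(b,c\in B\).
\end{definition}

\subsection{Completions and homotopy fixed points}

In this subsection, \(Y\) is a space homotopy equivalent to a finite complex.
Let \(\widehat Y\) be the Bousfield--Kan \(\F_3\)-completion of its singular
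simplicial set. We use the following standard facts (see~\cite{BK}). The
completion is a functor to Kan complexes, and there is a natural map
\(\operatorname{Sing}Y\to\widehat Y\), which is bijective on components.
Moreover, \(\widehat Y\) is the limit of a natural tower of Kan fibrations
\(\widehat Y_{r+1}\to\widehat Y_r\). Each \(\widehat Y_r\) has finitely many
components and finite homotopy groups, because it is built by finitely many
homotopy pullbacks from simplicial \(\F_3\)-vector spaces with finite
homotopy groups.

For a finite group~\(G\), let \(\mathbf EG\) be the usual contractible free
\(G\)-simplicial set. Its skeleta \(\mathbf EG^{(r)}\) are finite, and
connected for \(r\ge1\). The following theorem is the generalised Sullivan
conjecture at the prime~\(3\). Its proofs followed Miller's solution for
trivial actions~\cite{Miller}.

\begin{theorem}[\cite{Carlsson,DMN,Lannes}]
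\label{thm:sullivan}
Let~\(P\) be a finite \(3\)-group and~\(Y\) a finite \(P\)-CW complex. Then
the canonical map \(\widehat{Y^P}\to\Map^P(\mathbf EP,\widehat Y)\) is a weak
equivalence.
\end{theorem}

We apply it to compact smooth \(P\)-manifolds, which are finite \(P\)-CW
complexes by~\cite{Illman}, and to their joins.

\begin{definition}
Let a discrete group~\(\Gamma\) act on~\(Y\), and let it act freely on a
simplicial set~\(K\). We call~\(K\) \emph{cofinite} if it has finitely many
orbits of non-degenerate simplices. We say that \(K\)
\emph{obstructs}~\(Y\) if there is no equivariant simplicial map
\(K\to\widehat Y\).
\end{definition}

If \(K\) obstructs~\(Y\), then there is no continuous equivariant map
\(\abs K\to Y\). The next lemma is a form of Sullivan's compactness
argument~\cite{Sullivan}.

\begin{lemma}
\label{lem:compactness}
Let~\(K\) be an increasing union of invariant cofinite simplicial
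subsets~\(K^{(r)}\). If \(K\) obstructs~\(Y\), then so does~\(K^{(r)}\) for
all large~\(r\).
\end{lemma}

\begin{proof}
Otherwise, the spaces \(\Map^\Gamma(K^{(r)},\widehat Y_r)\) are all
non-empty. They form a tower of Kan fibrations with limit
\(\Map^\Gamma(K,\widehat Y)\). Each has finitely many components, by
induction over the orbits of simplices in~\(K^{(r)}\). So there is a
compatible sequence of components. Lifting paths gives a vertex of the limit,
a contradiction.
\end{proof}

\begin{lemma}
\label{lem:fixed}
Let~\(P\) be a finite \(3\)-group and~\(Y\) a finite \(P\)-CW complex.
\begin{enumerate}
\item\label{fixed1} Suppose that the action extends to a finite group~\(G\)
in which~\(P\) is normal, and that \(f\colon\mathbf EG\to\widehat Y\) is
\(G\)-equivariant. Then the component of~\(Y\) determined by~\(f\) contains a
\(G\)-invariant component of~\(Y^P\).
\item\label{fixed2} Suppose that the action extends to \(\Gamma\times P\). If
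a cofinite free \(\Gamma\)-simplicial set~\(K\) obstructs~\(Y^P\), then
\(K\times\mathbf EP^{(r)}\) obstructs~\(Y\) for all large~\(r\).
\end{enumerate}
\end{lemma}

\begin{proof}
In~\ref{fixed1}, we may use \(\mathbf EG\) as a model for \(\mathbf EP\).
Then the weak equivalence in Theorem~\ref{thm:sullivan} is \(G\)-equivariant,
and~\(f\) is a \(G\)-fixed vertex of its target. So~\(f\) determines a
\(G\)-invariant component of~\(Y^P\). Evaluation at a vertex of
\(\mathbf EG\) shows that it lies in the stated component of~\(Y\).

In~\ref{fixed2}, an equivariant map \(K\times\mathbf EP\to\widehat Y\) is the
same as a \(\Gamma\)-equivariant map
\(K\to\Map^P(\mathbf EP,\widehat Y)\). Since~\(K\) is free, such a map lifts
up to homotopy through the \(\Gamma\)-equivariant weak equivalence in
Theorem~\ref{thm:sullivan}. So \(K\times\mathbf EP\) obstructs~\(Y\), and
Lemma~\ref{lem:compactness} applies.
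\end{proof}

\section{When the conditional expectation maps traces to traces}
\label{sec:traces}

Let \(A\subseteq B\) be a unital inclusion with~\(B\) separable. We call a
conditional expectation \(E\colon B\to A\) \emph{tracial} if
\(E^*\tau=\tau\circ E\) is a trace for every \(\tau\in T(B)\). Then~\(E^*\) is
a continuous, affine, idempotent map on \(T(B)\). It need not be the
identity. This section gives a condition on \(T(B)\) that leaves very little
room for~\(E^*\).

\begin{lemma}
\label{lem:graded_tracial}
A conditional expectation that preserves a grading is tracial.
\end{lemma}

\begin{proof}
The subspace \(J_t=B_t\cap A\) is an ideal in~\(A\). So
\(J_t=J_t^*\subseteq B_{t^*}\) and \(B_tJ_t\subseteq B_{tt^*}\subseteq A\).
Let \((e_\lambda)\) be an approximate unit for~\(J_t\). If \(m\in B_t\), then
\(E(m)\in J_t\) and hence \(me_\lambda=E(m)e_\lambda\to E(m)\). Fix
\(\tau\in T(B)\) and work in~\(\R_\tau\). Then \(E(m)=mp_t\), where~\(p_t\)
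is the strong limit of \((e_\lambda)\).

Let \(\xi\in B_t\) and \(\eta\in B_u\). The set \(\eta J_{tu}\xi\) is
contained in~\(B_{ut}\) and in \(B_uB_{u^*t^*}B_t\subseteq A\). So it lies
in~\(J_{ut}\), and \(\eta p_{tu}\xi=\eta p_{tu}\xi p_{ut}\). Therefore,
\[
\tau(E(\xi\eta))=\tau(\eta p_{tu}\xi)=\tau(\eta p_{tu}\xi p_{ut}).
\]
The last expression does not change when we exchange \((\xi,t)\) and
\((\eta,u)\). So \(\tau\circ E\) is a trace.
\end{proof}

\begin{lemma}
\label{lem:extreme}
If~\(A\) is regular and~\(E\) is tracial, then~\(E^*\) maps
\(\partial T(B)\) to extreme points of \(E^*(T(B))\).
\end{lemma}

\begin{proof}
Let \(\tau\in\partial T(B)\) and \(E^*\tau=(\kappa+\kappa')/2\) with
\(\kappa,\kappa'\in E^*(T(B))\). Then \(\kappa|_A\le2\tau|_A\). So there is a
positive element~\(h\) in the centre of \(\pi_\tau(A)''\) with
\(\kappa(a)=\tau(ha)\) for \(a\in A\). Let~\(n\) be a normaliser. The
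identity \(\kappa(nan^*)=\kappa(an^*n)\) for \(a\in A\) gives
\(n^*hn=hn^*n\), as both sides lie in \(\pi_\tau(A)''\). Similarly,
\(nhn^*=hnn^*\). Hence
\[
\norm{hn-nh}_2^2=\tau(h^2nn^*)-2\tau(hnhn^*)+\tau(h^2n^*n)=0.
\]
So~\(h\) is central in the factor~\(\R_\tau\), and \(h=1\). Thus
\(\kappa=\kappa\circ E=\tau\circ E\).
\end{proof}

\begin{proposition}
\label{pro:rigid}
Let~\(\Delta\) be a metrisable Choquet simplex and
\(X\subseteq\partial\Delta\). Let the pairs \((x_l,y_l)\), \(l\ge1\), form a
dense subset of \(X\times X\), and let \(\lambda_l\in(0,1/2)\) be pairwise
distinct. Put \(\nu_l=\lambda_lx_l+(1-\lambda_l)y_l\) and assume that
\begin{equation}
\label{eq:closure}
\overline{\partial\Delta}=\partial\Delta\cup\{\nu_l:l\ge1\}.
\end{equation}
Let \(\Pi\colon\Delta\to\Delta\) be a continuous affine idempotent that maps
\(\partial\Delta\) to extreme points of \(\Pi(\Delta)\). Then \(\Pi|_X\) is
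either constant or the identity.
\end{proposition}

\begin{proof}
Fix~\(l\) with \(\Pi x_l\ne\Pi y_l\). We first show that
\(\Pi\nu_m=\Pi\nu_l\) implies \(m=l\). Applying~\(\Pi\) to a Riesz refinement
shows that the cone over \(\Pi(\Delta)\) also has the refinement property.
Refine the equation
\[
\lambda_l\Pi x_l+(1-\lambda_l)\Pi y_l=\lambda_m\Pi x_m+(1-\lambda_m)\Pi y_m
\]
in this cone. All four points are extreme in \(\Pi(\Delta)\), and the two on
the left differ. So each row and each column of the refinement has exactly
one non-zero entry. Then
\(\{\lambda_l,1-\lambda_l\}=\{\lambda_m,1-\lambda_m\}\), which gives \(m=l\).

Choose \(z_n\in\partial\Delta\) converging to~\(\nu_l\), and let~\(f\) be a
continuous real affine function on~\(\Delta\). Since \(\Pi z_n\) is extreme
in \(\Pi(\Delta)\), the set \(\Pi^{-1}(\Pi z_n)\) is a closed face
of~\(\Delta\). It contains \(\Pi z_n\). So it contains some
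\(w_n\in\partial\Delta\) with \(f(w_n)\ge f(\Pi z_n)\). Let~\(w\) be a limit
point of \((w_n)\). Then \(\Pi w=\Pi\nu_l\), which is not extreme in
\(\Pi(\Delta)\). So \(w\notin\partial\Delta\), and~\eqref{eq:closure} and the
first paragraph give \(w=\nu_l\). Thus \(f(\nu_l)\ge f(\Pi\nu_l)\) for
all~\(f\), that is, \(\Pi\nu_l=\nu_l\).

The segment from \(x_l\) to~\(y_l\) is a face of the simplex~\(\Delta\), and
it contains \(\Pi\nu_l\). So \(\Pi x_l=sx_l+(1-s)y_l\) for some
\(s\in[0,1]\). Applying~\(\Pi\) again gives \(s=1\), so \(\Pi x_l=x_l\).

If \(\Pi|_X\) is not constant, then for each \(x\in X\) there is \(y\in X\)
with \(\Pi x\neq\Pi y\). Approximating \((x,y)\) by pairs \((x_l,y_l)\) shows
that \(\Pi x=x\).
\end{proof}

\section{Bundles without fields of subalgebras}
\label{sec:bundles}

For \(k=3^m\) with \(m\ge1\), let \(\Heis(k)\subseteq\mathrm{SU}(k)\) be the
Heisenberg group generated by the translations and modulations on
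\(\ell^2(\F_3^m)\). It is a finite \(3\)-group and acts irreducibly. Its
conjugation action on~\(M_k\) is the sum of the \(k^2\) characters of its
abelianisation~\(\F_3^{2m}\). Its normaliser \(\mathrm{Cl}(k)\) in
\(\mathrm{SU}(k)\) is finite and induces the symplectic group
on~\(\F_3^{2m}\). So \(\mathrm{Cl}(k)\) permutes the non-trivial characters
transitively.

\subsection{Matrix fibres}
\label{sec:matrix}

Fix coprime positive integers \(a_1,a_2\), a positive multiple~\(t\) of
\(a_1a_2\), and a power~\(k\) of~\(3\) with \(k>2t^3\). Put \(N=tk\) and
\(\ell_i=N/a_i\ge k\). Fix arbitrary unitary identifications
\begin{equation}
\label{eq:decompositions}
\C^N\cong\C^{a_1}\otimes\C^{\ell_1}\cong\C^{a_2}\otimes\C^{\ell_2}
\cong\C^t\otimes\C^k.
\end{equation}
We define finite groups \(G_i\subseteq\mathrm U(N)\) with normal
\(3\)-subgroups~\(H_i\). They act on the second tensor factor of the
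\(i\)th decomposition. For \(i=1,2\), the group~\(H_i\) consists of the
diagonal \(\ell_i\times\ell_i\)-matrices whose diagonal entries are cube
roots of unity, and~\(G_i\) is generated by~\(H_i\) and the permutation
matrices. We put \(H_3=\Heis(k)\) and \(G_3=\mathrm{Cl}(k)\).

Let~\(\Omega\) be the set of unital \(\Cst\)-subalgebras of~\(M_N\) other
than \(\C1\) and~\(M_N\). We identify a subalgebra with the trace-preserving
conditional expectation onto it. Then~\(\Omega\) is a finite union of
\(\mathrm U(N)\)-orbits in \(\End(M_N)\). So it is a compact manifold whose
components are the conjugacy classes.

\begin{lemma}
\label{lem:head}
No component of~\(\Omega\) contains a \(G_i\)-invariant component
of~\(\Omega^{H_i}\) for each of \(i=1,2,3\).
\end{lemma}

\begin{proof}
Suppose that there is such a conjugacy class. Let~\(d\) be the dimension of
its members, and choose~\(C_i\) in the invariant component
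of~\(\Omega^{H_i}\). The multiplicity of a character of~\(H_i\) in a
subalgebra is locally constant on~\(\Omega^{H_i}\). So the multiplicities
in~\(C_i\) are constant along \(G_i\)-orbits of characters.

For \(i=1,2\), the fixed space of~\(H_i\) in~\(M_N\) is the block diagonal
algebra \(\bigoplus_{j=1}^{\ell_i}M_{a_i}\). The off-diagonal blocks are the
eigenspaces of pairwise distinct characters, which~\(G_i\) permutes
transitively. Hence
\[
d=\alpha_i+\beta_i\ell_i(\ell_i-1)
\quad\text{for integers}\quad
0\le\alpha_i\le a_i^2\ell_i,\quad 0\le\beta_i\le a_i^2.
\]
This gives \(\abs{d/N^2-\beta_i/a_i^2}\le1/\ell_i\le1/k\). So
\(\beta_1/a_1^2\) and \(\beta_2/a_2^2\) differ by at most
\(2/k<(a_1a_2)^{-2}\), and are therefore equal. Since \(a_1\) and~\(a_2\) are
coprime, their common value is \(0\) or~\(1\). If it is~\(1\), then~\(C_1\)
contains all off-diagonal blocks, so \(C_1=M_N\). This is excluded. Thus
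\(\beta_1=\beta_2=0\) and \(d\le a_1N\le t^2k<k^2-1\).

The same argument for~\(H_3\) gives \(d=\alpha_3+\beta_3(k^2-1)\) with
\(0\le\alpha_3\le t^2\). So \(\beta_3=0\) and \(d\le t^2<k\).

Now let \(i=1\) or \(i=2\). Since \(\beta_i=0\), all members of the invariant
component are block diagonal. A minimal projection of such a subalgebra has a
vector of block ranks in~\(\Z^{\ell_i}\). The set of these vectors has at
most \(d<\ell_i\) elements. It is constant on the component, because nearby
members of~\(\Omega\) are conjugate by a unitary close to~\(1\). So it is
invariant under all permutations of the coordinates. A non-constant vector
has at least~\(\ell_i\) different permutations. Hence all these vectors are
constant.

So the rank of a minimal projection of~\(C_1\) is divisible by both
\(\ell_1\) and~\(\ell_2\), and hence by~\(N\). Then \(C_1=\C1\), a
contradiction.
\end{proof}

Let~\(\Gamma_0\) be the subgroup of \(\mathrm U(N)\) generated by
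\(G_1,G_2,G_3\), with the discrete topology. For \(1\le r\le\infty\), the
simplicial set \(\Gamma_0\times_{G_i}\mathbf EG_i^{(r)}\) has vertex
set~\(\Gamma_0\). Glue these three simplicial sets to the edges
\(\Gamma_0\times[0,1]\), along \(\Gamma_0\times\{0\}\) for \(i=1,3\) and
along \(\Gamma_0\times\{1\}\) for \(i=2\). The result~\(K^{(r)}\) is
connected, has a free \(\Gamma_0\)-action, and is cofinite if \(r<\infty\).

\begin{corollary}
\label{cor:head}
There is a finite~\(r\) such that \(K_0=K^{(r)}\) obstructs~\(\Omega\).
\end{corollary}

\begin{proof}
An equivariant map \(K^{(\infty)}\to\widehat\Omega\) lands in a single
component and restricts to \(G_i\)-equivariant maps on \(\mathbf EG_i\). This
is impossible by Lemmas \ref{lem:fixed}.\ref{fixed1} and~\ref{lem:head}. Now
use Lemma~\ref{lem:compactness}.
\end{proof}

\subsection{Hyperfinite fibres}
\label{sec:hyperfinite}

For \(j\ge1\), let \(W_j=\C^{k_j}\) and \(P_j=\Heis(k_j)\) for some
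powers~\(k_j\) of~\(3\). Put
\(\Gamma_m=\Gamma_0\times P_1\times\dots\times P_m\). This group acts by
conjugation on
\[
U_m=\Hom\bigl(M_N,\ M_N\otimes\End(W_1\otimes\dots\otimes W_m)^0\bigr),
\]
where the superscript denotes the matrices of trace zero. We give spaces of
linear maps the Hilbert--Schmidt norm for the normalised traces. Let
\[
Y_m=\Omega*\mathbb S(U_m)
\]
be the join of~\(\Omega\) with the unit sphere of~\(U_m\), so
\(Y_0=\Omega\). Schur's Lemma gives \(Y_m^{P_m}=Y_{m-1}\). By
Corollary~\ref{cor:head} and Lemma~\ref{lem:fixed}.\ref{fixed2}, we may
successively choose connected finite skeleta~\(Z_m\) of \(\mathbf EP_m\) such
that
\begin{equation}
\label{eq:tower}
K_m=K_{m-1}\times Z_m\quad\text{obstructs}\quad Y_m.
\end{equation}
The choice of~\(Z_m\) does not depend on~\(k_j\) for \(j>m\). The group
\(\Gamma_\infty=\bigcup\Gamma_m\) acts on the space
\(K_\infty=\abs{K_0}\times\prod_j\abs{Z_j}\), and \(K_\infty/\Gamma_0\) is
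compact. Base vertices of the~\(Z_j\) give \(\Gamma_m\)-equivariant
embeddings \(\abs{K_m}\subseteq K_\infty\).

\begin{proposition}
\label{pro:tail}
For each \(\eta>0\) there is \(\delta=\delta(N,\eta)\in(0,1/2]\) with the
following property, for all choices of \(k_j\) and~\(Z_j\) as above.
Let~\(\Gamma_\infty\) act on a \(\mathrm{II}_1\) factor~\(\R\). Let
\(e\in\R\) be an invariant projection of trace at least \(1-\delta\), with an
equivariant identification
\[
e\R e=M_N\otimes\overline{\bigotimes}_{j\ge1}\End(W_j).
\]
Let \(x\mapsto E_x\) be an equivariant map from~\(K_\infty\) to the
trace-preserving conditional expectations on~\(\R\), which is continuous for
the strong operator topology on \(L^2(\R)\). Define \(T_x\in\End(M_N)\) by
\[
\tr(z^*T_xy)=\tau_{e\R e}\bigl(z^*E_x(y)e\bigr),\qquad y,z\in M_N,
\]
where \(\tau_{e\R e}\) is the normalised trace. Then there is~\(x\) such
that~\(T_x\) has distance less than~\(\eta\) from \(\Id\) or from
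\(\tr(\cdot)1\).
\end{proposition}

\begin{proof}
Shrinking~\(\eta\), we may assume that the nearest point map is a continuous
retraction~\(\varrho\) from the open \(\eta\)-neighbourhood of~\(\Omega\)
onto~\(\Omega\). It is equivariant. Below, the constants in \(O(\cdot)\) are
absolute.

Define \(\Phi_x(y)=eE_x(y)e\) for \(y\in e\R e\). This map is a completely
positive contraction, and a self-adjoint contraction on \(L^2(e\R e)\). Since
\(\norm{z-eze}_2\le2\sqrt\delta\norm z\) for \(z\in\R\), we have
\begin{equation}
\label{eq:almost}
\norm{\Phi_x(e)-e}_2=O(\sqrt\delta),\qquad
\norm{\Phi_x^2y-\Phi_xy}_2=O(\sqrt\delta)\quad\text{for }\norm y\le1.
\end{equation}
Let~\(Q_m\) be the trace-preserving expectation of \(e\R e\) onto
\(M_N\otimes\End(W_1\otimes\dots\otimes W_m)\). Then
\(T_x=Q_0\Phi_x|_{M_N}\). The functions
\(x\mapsto\norm{(1-Q_m)\Phi_x|_{M_N}}\) are continuous and
\(\Gamma_0\)-invariant, and they decrease to~\(0\). By Dini's Theorem, we can
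fix~\(m\) such that this function is at most~\(\sqrt\delta\) everywhere. Put
\[
F_x=(Q_m-Q_0)\Phi_x|_{M_N}\in U_m.
\]
If \(F_x=0\), then \(\norm{T_xy-\Phi_xy}_2\le\sqrt\delta\) for~\(y\) in the
unit ball of~\(M_N\). Together with~\eqref{eq:almost}, this gives
\[
\norm{T_x1-1}_2=O(\sqrt\delta),\qquad
\norm{T_x^2y-T_xy}_2=O(\sqrt\delta)\quad\text{for }\norm y\le1.
\]

The completely positive contractions on~\(M_N\) that are self-adjoint on
\(L^2(M_N)\) form a compact set containing~\(T_x\). A unital idempotent~\(T\)
in this set preserves the trace. For~\(y\) in its range, the inequality
\(T(y^*y)\ge y^*y\) is then an equality, so~\(T\) is the expectation onto a
subalgebra. By compactness, there is~\(\delta\), depending only on \(N\)
and~\(\eta\), for which \(F_x=0\) implies that~\(T_x\) has distance less
than~\(\eta\) from \(\Omega\cup\{\Id,\tr(\cdot)1\}\).

Suppose that the conclusion fails for this~\(\delta\). Put
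\(c(x)=\max\{0,\eta-\dist(T_x,\Omega)\}\). Then \(c(x)+\norm{F_x}>0\) for
all~\(x\). In join coordinates, the formula
\[
x\mapsto\frac{c(x)}{c(x)+\norm{F_x}}\,\varrho(T_x)
+\frac{\norm{F_x}}{c(x)+\norm{F_x}}\,\frac{F_x}{\norm{F_x}}
\]
defines a continuous \(\Gamma_m\)-equivariant map \(\abs{K_m}\to Y_m\). This
contradicts~\eqref{eq:tower}.
\end{proof}

\section{An indecomposable nuclear \texorpdfstring{\(\Cst\)}{C*}-algebra}
\label{sec:main}

\begin{theorem}
\label{thm:main}
There is a unital, simple, separable, infinite-dimensional
\(\Cst\)-algebra~\(B\) that is an inductive limit of subhomogeneous
\(\Cst\)-algebras and has the following properties:
\begin{enumerate}
\item\label{main1} if \(A\subseteq B\) is regular and there is a tracial
conditional expectation \(B\to A\), then \(A=\C1\) or \(A=B\);
\item\label{main2} if~\(A\) is the unit fibre of an inverse semigroup grading
on~\(B\) that is preserved by a conditional expectation, then \(A=B\);
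\item\label{main3} the only noncommutative Cartan subalgebra of~\(B\)
is~\(B\).
\end{enumerate}
\end{theorem}

Such an inductive limit is nuclear, stably finite and quasidiagonal, and it
satisfies the UCT. By~\cite{Li}, the algebra~\(B\) cannot absorb the
Jiang--Su algebra. The exception \(A=\C1\) in~\ref{main1} is unavoidable
because unitaries normalise~\(\C1\). To remove it in~\ref{main2}, we must
also show that~\(B\) is not a twisted group \(\Cst\)-algebra.

The proof occupies the rest of this section. Representations of the building
blocks are understood to be unital and finite-dimensional. Two of them are
\emph{homotopic} if, up to unitary equivalence, they are joined by a
pointwise continuous path of representations.

\subsection{Building blocks}

A \emph{piece} consists of a countable discrete group~\(\Gamma\), a connected
cofinite free \(\Gamma\)-simplicial set~\(K\) with a base vertex~\(o\), and a
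finite-dimensional unitary representation~\(V\) of~\(\Gamma\). The
equivariant continuous functions \(\abs K\to\End(V)\) form a homogeneous
\(\Cst\)-algebra~\(D\) with compact connected spectrum \(\abs K/\Gamma\). We
call the piece a \emph{point} if~\(\Gamma\) is trivial and~\(K\) is a single
vertex.

Take finitely many pieces, indexed by a set~\(I\), one of which is a point
with index~\(*\). For each \(i\ne*\), take unital embeddings
\(\alpha_i\colon\End(V_*)\to M_{L_i}\) and
\(\beta_i\colon\End(V_i)\to M_{L_i}\). The resulting \emph{block} is the
algebra of all
\[
\bigl((f_i),(g_i)\bigr)\in
\bigoplus_{i\in I}D_i\oplus\bigoplus_{i\neq*}\mathrm C([0,1],M_{L_i})
\quad\text{with}\quad
g_i(0)=\alpha_i(f_*),\quad g_i(1)=\beta_i(f_i(o_i)).
\]
It is unital, separable and subhomogeneous. Its irreducible representations
are the evaluations~\(\ev_x\) at points \(x\in\abs{K_i}\) and the evaluations
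at interior points of the intervals.

\begin{lemma}
\label{lem:paths}
Let \(\pi,\pi'\) be representations of a block and \(\varepsilon>0\). There
is a path \((\pi_s)_{s\in[0,1]}\) from a multiple of~\(\pi\) to a multiple
of~\(\pi'\) such that each~\(\pi_s\) contains \(\pi\) or~\(\pi'\), and
\(\tr\circ\pi_s\) is within~\(\varepsilon\) in norm of a convex combination
of \(\tr\circ\pi\) and \(\tr\circ\pi'\).
\end{lemma}

\begin{proof}
The pieces are connected, and each is joined to~\(*\) by an interval. So
every irreducible representation has a multiple that is homotopic to a
multiple of~\(\ev_*\). Hence there is a path from a multiple of~\(\pi\) to a
multiple of~\(\pi'\). Take the direct sum of \(r\ge2\) copies of this path,
and traverse them one after the other. At each time, \(r-1\) copies are at an
endpoint. So the error in the trace is at most~\(2/r\).
\end{proof}

\subsection{The inductive system}

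We construct blocks~\(B_n\) with pieces \((\Gamma_{i,n},K_{i,n},V_{i,n})\),
\(i\in I_n\), and unital homomorphisms \(\varphi_n\colon B_n\to B_{n+1}\).
The sets~\(I_n\) increase, and an index in \(I_{n+1}\setminus I_n\) is
\emph{born at stage \(n+1\)}. Each index is either a point at all stages or a
\emph{region}. For a region, the simplicial sets at successive stages are
\(K_0,K_1,\dotsc\) as in Section~\ref{sec:bundles}. We use base vertices to
embed each of them in the next. Each index has a tolerance
\(\delta_i\le1/2\), which is~\(1/2\) for points. Each~\(B_n\) has two
representations whose dimensions differ by one. We start with \(B_0=\C\),
\(I_0=\{*\}\).

Let~\(B_n\) be constructed. Choose a dense sequence in~\(B_n\). Choose also a
dense sequence in \(\abs{K_{i,n}}\) for \(i=*\) and for each region
\(i\in I_n\). Let \(\mathcal F_n\subseteq B_n\) and
\(F_n\subseteq\bigsqcup_i\abs{K_{i,n}}\) consist of the images of the first
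\(n+1\) terms of all sequences of the first and second kind chosen so far.
Choose a representation~\(\sigma_0\) of~\(B_n\) with
\(\norm{\sigma_0(b)}\ge\norm b/2\) for \(b\in\mathcal F_n\). Then choose
representations \(\sigma,\sigma'\), both containing~\(\sigma_0\), with
\(\dim\sigma'=\dim\sigma+1\). We now define the pieces of~\(B_{n+1}\)
together with the homomorphisms from~\(B_n\) to their algebras.

\smallskip
\emph{Step 1: the old indices.} Let \(i\in I_n\). Let \(W=\C^k\) and
\(V_{i,n+1}=(V_{i,n}\otimes W)\oplus\C^{\dim\sigma}\), where~\(k\) is a power
of~\(3\) so large that
\begin{equation}
\label{eq:loss}
\dim\sigma\le2^{-n-1}\delta_i\dim V_{i,n+1}.
\end{equation}
If~\(i\) is a point, it stays a point. If~\(i\) is a region, put
\(\Gamma_{i,n+1}=\Gamma_{i,n}\times\Heis(k)\) and
\(K_{i,n+1}=K_{i,n}\times Z\), with~\(Z\) chosen as in~\eqref{eq:tower}. The
group acts on \(V_{i,n}\otimes W\) by the tensor product representation, and
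trivially on \(\C^{\dim\sigma}\). In both cases, we map \(b\in B_n\) to the
equivariant function
\begin{equation}
\label{eq:connecting}
(x,z)\mapsto(\ev_x(b)\otimes1_W)\oplus\sigma(b).
\end{equation}

\emph{Step 2: a new point.} Let \(\rho_1=(\ev_*\otimes1_W)\oplus\sigma\) be
the representation that Step~1 assigns to~\(*\). Add a point with the
representation \(\rho_2=(\ev_*\otimes1_W)\oplus\sigma'\). The dimensions
\(a_1,a_2\) of \(\rho_1,\rho_2\) differ by one. So~\(B_{n+1}\) will have two
representations of consecutive dimensions.

\smallskip
\emph{Step 3: a new region.} Apply Lemma~\ref{lem:paths} to \(\rho_1,\rho_2\)
and \(\varepsilon=2^{-n}\). The dimension~\(t\) of the resulting
representations~\(\pi_s\) is a multiple of \(a_1a_2\). Choose a power
\(k>2t^3\) of~\(3\) and put \(N=tk\). Choose the
decompositions~\eqref{eq:decompositions} of \(\C^N=\C^t\otimes\C^k\) so that
\(\pi_0\otimes1_k=\rho_1\otimes1\) and \(\pi_1\otimes1_k=\rho_2\otimes1\).
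Then \(G_1\) and~\(G_3\) commute with the image of \(\pi_0\otimes1_k\),
and~\(G_2\) commutes with the image of \(\pi_1\otimes1_k\).

Add the piece \((\Gamma_0,K_0,\C^N)\) from Corollary~\ref{cor:head} as a
region, with the tolerance \(\delta(N,2^{-n})\) from
Proposition~\ref{pro:tail}. We map \(b\in B_n\) to the equivariant function
that is \(\pi_s(b)\otimes1_k\) on the edge \(\{1\}\times[0,1]\) and is
constant on the three copies of \(\mathbf EG_i^{(r)}\) attached to this edge.
It is well defined by the commutation relations just noted.

\smallskip
\emph{Step 4: markers.} Give each pair \((x,y)\in F_n\times F_n\) that has no
weight yet a weight \(\lambda(x,y)\in(0,2^{-n-1})\), such that different pairs
always have different weights. For every \((x,y)\in F_n\times F_n\), add a
point, called a \emph{marker}. Its representation is
\(\ev_x^{\oplus r}\oplus\ev_y^{\oplus r'}\oplus\sigma\), where \(r,r'\) are
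chosen so that its normalised trace is within~\(2^{-n}\) of
\[
\lambda(x,y)\tr\circ\ev_x+(1-\lambda(x,y))\tr\circ\ev_y.
\]

\emph{Step 5: the intervals.} For each \(i\in I_{n+1}\setminus\{*\}\), apply
Lemma~\ref{lem:paths} with \(\varepsilon=2^{-n}\) to~\(\rho_1\) and to the
representation of~\(B_n\) at the base vertex of the \(i\)th piece. The
endpoints of the path determine \(L_i,\alpha_i,\beta_i\), and the path gives
a homomorphism \(B_n\to\mathrm C([0,1],M_{L_i})\).

\smallskip
This defines \(B_{n+1}\) and~\(\varphi_n\). Let
\(B=\varinjlim(B_n,\varphi_n)\). We often suppress the maps \(B_m\to B_n\)
and \(B_n\to B\).

\begin{lemma}
\label{lem:simple}
The algebra~\(B\) is simple.
\end{lemma}

\begin{proof}
A non-zero ideal of~\(B\) contains the image of some \(b\in B_m\) whose norm
in~\(B\) is~\(1\). Let~\(b'\) be a term of the dense sequence in~\(B_m\) with
\(\norm{b-b'}<1/4\). For large~\(n\), the image of~\(b'\) lies
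in~\(\mathcal F_n\) and has norm at least~\(3/4\). So the
representation~\(\sigma_0\) of~\(B_n\) does not vanish on~\(b\). By
construction, \(\pi\circ\varphi_n\) contains~\(\sigma_0\) for every
irreducible representation~\(\pi\) of~\(B_{n+1}\). So~\(b\) is full
in~\(B_{n+1}\), and the ideal contains~\(1\).
\end{proof}

\subsection{The traces}

Fix an index~\(i\). Form the inductive limit of the algebras
\(\End(V_{i,n})\) along the non-unital maps
\(y\mapsto(y\otimes1_W)\oplus0\). By~\eqref{eq:loss}, it has a unique tracial
state, which generates a \(\mathrm{II}_1\) factor~\(\R_i\). The unit~\(e_n\)
of \(\End(V_{i,n})\) has trace at least \(1-2^{-n}\delta_i\).

Let \(K_{i,\infty}\) be the inverse limit of the spaces \(\abs{K_{i,n}}\). For
\(x\in K_{i,\infty}\), let \(\ev_{x,n}\) be the evaluation of~\(B_n\) at the
image of~\(x\). If \(b\in B_m\), then~\eqref{eq:connecting} shows that
\(\ev_{x,n+1}(b)\) is obtained from \(\ev_{x,n}(b)\) by adding a summand
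under \(e_{n+1}-e_n\) that does not depend on~\(x\). So the strong limits
\(\pi_x(b)=\lim_n\ev_{x,n}(b)\) define a unital homomorphism
\(\pi_x\colon B\to\R_i\), and \(x\mapsto\pi_x(b)\) is norm continuous for
each \(b\in B\). For \(b\in B_n\), the projection~\(e_n\) commutes with
\(\pi_x(b)\), and \(e_n\pi_x(b)=\ev_{x,n}(b)\).

Since \(\ev_{x,n}\) is surjective and \(e_n\to1\), the range of~\(\pi_x\) is
weakly dense in~\(\R_i\). In particular, \(B\) is infinite-dimensional.
Composing~\(\pi_x\) with the trace of~\(\R_i\) gives an extreme
trace~\(\tau_x\), and~\(\pi_x\) identifies \(\R_{\tau_x}\) with~\(\R_i\). For
\(i\in I_n\), we have
\begin{equation}
\label{eq:trace_estimate}
\norm{\tau_x|_{B_n}-\tr\circ\ev_{x,n}}\le2^{1-n}.
\end{equation}
If~\(i\) is a region, then the groups \(\Gamma_{i,n}\) act compatibly
on~\(\R_i\) by conjugation, and \(\pi_{\gamma x}=\gamma\circ\pi_x\). So
\(\tau_{\gamma x}=\tau_x\). Hence
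\(X_i=\{\tau_x:x\in K_{i,\infty}\}\) is compact for every index~\(i\). Write
\(X_*=\{\tau_*\}\) and put
\[
X=\{\tau_*\}\cup\bigcup_{i\text{ a region}}X_i.
\]
Enumerate the pairs in Step~4 as \((x_l,y_l)\), with weights~\(\lambda_l\).
Then \(\lambda_l\to0\), and the pairs \((\tau_{x_l},\tau_{y_l})\) are dense in
\(X\times X\). Let
\(\nu_l=\lambda_l\tau_{x_l}+(1-\lambda_l)\tau_{y_l}\).

\begin{lemma}
\label{lem:simplex}
Any sequence of traces taken from pairwise different regions converges
to~\(\tau_*\). Moreover,
\(\overline{\partial T(B)}=\partial T(B)\cup\{\nu_l:l\ge1\}\).
\end{lemma}

\begin{proof}
Let~\(i\) be born at stage \(n+1\) and let \(\tau\in X_i\). By
\eqref{eq:loss} and~\eqref{eq:trace_estimate}, the restriction of~\(\tau\)
to~\(B_n\) is within \(O(2^{-n})\) of that of~\(\tau_*\) if~\(i\) comes from
Step 2 or~3. It is within \(O(2^{-n})\) of that of~\(\nu_l\) if~\(i\) is a
marker for \((x_l,y_l)\). This proves the first claim and shows that~\(X\) is
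compact. It also shows that~\(\nu_l\) is a limit of marker traces, which are
extreme.

Let \(\mathcal T=\bigcup_iX_i\subseteq\partial T(B)\). A sequence
in~\(\mathcal T\) has a subsequence that either stays in one compact
set~\(X_i\) or has birth stages tending to infinity. In the second case, each
of its limit points is \(\tau_*\) or lies in the closure of
\(\{\nu_l:l\ge1\}\). Since \(\lambda_l\to0\) and~\(X\) is compact, we get
\(\overline{\mathcal T}\subseteq\mathcal T\cup\{\nu_l:l\ge1\}\).

Let \(b\in B_m\) be a self-adjoint contraction, \(\tau\in T(B)\) and
\(n\ge m\). The extreme traces of~\(B_{n+1}\) come from its irreducible
representations. So \(\tau(b)\le\sup_\pi\tr(\pi(b))\), where~\(\pi\) runs
through these representations. By Step~5 and~\eqref{eq:trace_estimate}, this
supremum is at most \(\sup_{\tau'\in\mathcal T}\tau'(b)+O(2^{-n})\). Letting
\(n\to\infty\) and using the Hahn--Banach Theorem, we see that \(T(B)\) is the
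closed convex hull of~\(\mathcal T\). Milman's converse of the Krein--Milman
Theorem now gives \(\partial T(B)\subseteq\overline{\mathcal T}\).
\end{proof}

\subsection{Fields of expectations and the proof of the theorem}

\begin{proposition}
\label{pro:fields}
If \((E_\tau)_{\tau\in X}\) is a continuous field of expectations, then the
range of \(E_{\tau_*}\) is \(\C1\) or \(\R_{\tau_*}\).
\end{proposition}

\begin{proof}
Let~\(i\) be the region born at stage \(n+1\). For \(x\in K_{i,\infty}\),
use~\(\pi_x\) to transport \(E_{\tau_x}\) to an expectation~\(E_x\)
on~\(\R_i\). The map \(x\mapsto E_x\) is equivariant because
\(\tau_{\gamma x}=\tau_x\) and \(\pi_{\gamma x}=\gamma\circ\pi_x\). The
functions \(x\mapsto\langle E_x\pi_x(b),\pi_x(c)\rangle\) are continuous.
Since each~\(\pi_x\) has dense range in \(L^2(\R_i)\) and depends
continuously on~\(x\), the map \(x\mapsto E_x\) is weakly continuous. Being
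projection-valued, it is strongly continuous.

The projection \(e=e_{n+1}\) is invariant and has trace at least
\(1-2^{-n-1}\delta_i\). By Step~1, the corner \(e\R_ie\) is equivariantly
isomorphic to \(M_N\otimes\overline\bigotimes_j\End(W_j)\). So
Proposition~\ref{pro:tail} gives~\(x\) such that~\(T_x\) is within~\(2^{-n}\)
of \(\Id\) or of \(\tr(\cdot)1\). Put \(\tau_n=\tau_x\).

Let \(b\in B_n\) be a contraction and \(y=e\pi_x(b)\in M_N\). Then
\(\norm{\pi_x(b)-y}_2=O(2^{-n/2})\), and so
\[
\norm{E_x\pi_x(b)}_2^2=\tr(y^*T_xy)+O(2^{-n/2}).
\]
Hence \(\norm{E_{\tau_n}\pi_{\tau_n}(b)}_2^2\) is within \(O(2^{-n/2})\) of
\(\tau_n(b^*b)\) in the first case, and of \(\abs{\tau_n(b)}^2\) in the
second. One of the two cases occurs for infinitely many~\(n\). By
Lemma~\ref{lem:simplex}, \(\tau_n\to\tau_*\). Continuity of the field
therefore shows that \(\norm{E_{\tau_*}\pi_{\tau_*}(b)}_2^2\) equals
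\(\tau_*(b^*b)\) for all \(b\in B\), or equals \(\abs{\tau_*(b)}^2\) for all
\(b\in B\). So \(E_{\tau_*}\) is the identity or the projection
onto~\(\C1\).
\end{proof}

The last preparation is a determinant argument in the style
of~\cite{dlHS}.

\begin{lemma}
\label{lem:commutators}
If a scalar \(z\in\T\) is a product of commutators of unitaries in~\(B\),
then \(z=1\).
\end{lemma}

\begin{proof}
Write \(z=\exp(2\pi\mathrm i\theta)\) and let \(\varepsilon>0\).
Approximating the unitaries, we find~\(n\) and a self-adjoint \(h\in B_n\)
with \(\norm h<\varepsilon\) such that \(\exp(2\pi\mathrm i(\theta+h))\) is a
product of commutators of unitaries in~\(B_n\). Taking determinants gives
\(\Tr\rho(\theta+h)\in\Z\) for every representation~\(\rho\) of~\(B_n\). So
this number is invariant under homotopy of~\(\rho\). By
Lemma~\ref{lem:paths}, \(\kappa=\tr\rho(\theta+h)\) does not depend
on~\(\rho\). Since \(\kappa\dim\rho\in\Z\) for two representations of
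consecutive dimensions, \(\kappa\) is an integer. And
\(\abs{\theta-\kappa}<\varepsilon\). Hence \(\theta\in\Z\).
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
We have seen that~\(B\) is simple and infinite-dimensional. In particular,
all its traces are faithful.

Let~\(A\) be regular and let \(E\colon B\to A\) be tracial. By Lemmas
\ref{lem:extreme} and~\ref{lem:simplex}, Proposition~\ref{pro:rigid} applies
to~\(E^*\). So~\(E^*\) is either the identity or constant on~\(X\).

Suppose first that \(\tau\circ E=\tau\) for all \(\tau\in X\). Then~\(E\)
extends to trace-preserving expectations
\(E_\tau\colon\R_\tau\to\pi_\tau(A)''\). They form a continuous field because
\(\tau\mapsto\tau(c^*E(b))\) is continuous. By
Proposition~\ref{pro:fields}, \(E_{\tau_*}\) is the identity or has
range~\(\C1\). Since \(\pi_{\tau_*}\) is faithful, \(A=B\) or \(A=\C1\).

Suppose now that~\(E^*\) is constant on~\(X\). Then all \(\tau\in X\) have
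the same restriction to~\(A\). Assume \(A\neq\C1\). Then
\(\pi_{\tau_*}(A)''\) contains a projection of trace \(s\in(0,1)\). It is the
\(2\)-norm limit of a sequence of positive contractions in~\(A\). This
sequence is Cauchy in the \(2\)-norms of all \(\tau\in X\), uniformly
in~\(\tau\). So it converges to projections \(q_\tau\in\R_\tau\) of
trace~\(s\), and \(\tau\mapsto\tau(\pi_\tau(b)q_\tau)\) is continuous for
each \(b\in B\). Therefore,
\[
E_\tau(y)=\frac{\tau(yq_\tau)}{s}\,q_\tau
+\frac{\tau(y(1-q_\tau))}{1-s}\,(1-q_\tau)
\]
defines a continuous field of expectations with two-dimensional ranges. This
contradicts Proposition~\ref{pro:fields}. So \(A=\C1\), and~\ref{main1} is
proved.

Let \((B_t)_{t\in S}\) be a grading preserved by a conditional
expectation~\(E\). By Lemma~\ref{lem:graded_tracial} and~\ref{main1}, it
remains to exclude \(B_1=\C1\). In that case, \(B_t^*B_t\) and \(B_tB_t^*\)
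consist of scalars, so each non-zero~\(B_t\) is spanned by a unitary. The
unitaries in \(\bigcup_tB_t\) form a group~\(\mathcal U\) that
contains~\(\T\) and spans a dense subspace of~\(B\). The state~\(E\) vanishes
on \(\mathcal U\setminus\T\) because it preserves the grading.

By Lemma~\ref{lem:commutators}, \(\T\) embeds into the abelianisation
of~\(\mathcal U\). Since~\(\T\) is divisible, its identity map extends to a
character of~\(\mathcal U\). Let~\(G\) be the kernel of this character.
Then~\(G\) spans a dense subspace of~\(B\), and~\(E\) vanishes on
\(G\setminus\{1\}\). So the GNS representation of~\(E\) identifies the simple
algebra~\(B\) with \(\Cst_\red(G)\). As~\(B\) is nuclear, \(G\) is
amenable~\cite{Lance}. Then~\(B\) has a one-dimensional representation, which
is impossible. This proves~\ref{main2}.

Finally, \ref{main2} implies~\ref{main3} by the results of~\cite{KM} recalled
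in Section~\ref{sec:gradings}.
\end{proof}

\section{Consequences and limits of the theorem}
\label{sec:consequences}

\subsection{Crossed products and Fell bundles}

\begin{corollary}
Let~\(B\) be the algebra in Theorem~\textup{\ref{thm:main}}.
\begin{enumerate}
\item\label{cor1} If \(B\cong A\rtimes_\red S\) for a closed action of an
inverse semigroup by Hilbert bimodules, then the isomorphism identifies~\(A\)
with~\(B\).
\item\label{cor2} If \(B\cong\Cst_\red(H,\mathcal A)\) for a Fell
bundle~\(\mathcal A\) over a locally compact Hausdorff \'etale
groupoid~\(H\), then all fibres of~\(\mathcal A\) over non-unit arrows
vanish.
\item\label{cor3} The algebra~\(B\) is not a reduced twisted crossed product
by a non-trivial discrete group. It has no twisted Hausdorff \'etale groupoid
model and no Cartan subalgebra in Renault's sense.
\end{enumerate}
\end{corollary}

\begin{proof}
Statement~\ref{cor1} is Theorem~\ref{thm:main}.\ref{main2} combined with
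\cite[Corollary~3.8]{KM}. In~\ref{cor2}, the spaces of sections over open
bisections form a grading (see \cite[Example~2.12]{KM}). The unit space
of~\(H\) is open and closed. So restriction to it is a conditional
expectation that preserves this grading. It must be the identity map, which
gives~\ref{cor2}. Twisted group actions and twisted groupoids give Fell
bundles with non-zero fibres over all arrows, and~\(B\) is not commutative.
So~\ref{cor3} follows from~\ref{cor2} and~\cite{Renault}.
\end{proof}

These statements concern~\(B\) itself and not its Morita equivalence class.
For instance, the diagonal \(B\oplus B\subseteq M_2(B)\) is the unit fibre of
a \(\Z/2\)-grading.

\subsection{Regular subalgebras without conditional expectations}

The conditional expectation cannot be omitted from
Theorem~\ref{thm:main}.\ref{main1}. Nor can closedness be omitted from the
discussion of gradings, since every regular subalgebra is the unit fibre of
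some grading \cite[Proposition~2.5]{KM}. The following proposition applies to
our algebra. Its proof uses a perturbation argument of Blackadar and
Kirchberg~\cite{BlackadarKirchberg}.

\begin{proposition}
\label{pro:sharp}
Every unital, simple, separable, infinite-dimensional, quasidiagonal
\(\Cst\)-algebra~\(B\) has a regular subalgebra~\(A\) with
\(\C1\neq A\neq B\).
\end{proposition}

\begin{proof}
Represent~\(B\) irreducibly on~\(\mathcal H\). The image contains no non-zero
compact operators. So any finite subset of~\(B\) almost commutes, to any
given precision, with some finite rank projection that dominates a given one
(see \cite[Section~7.2]{BO}).

Let~\(q\) have finite rank, and let \(b\in B\) be self-adjoint with
\(\norm{[b,q]}<\varepsilon\). Kadison's Transitivity Theorem gives a
self-adjoint \(c\in B\) with \(cq=(1-q)bq\) and \(\norm c\le2\varepsilon\).
The corrected element \(b-c\) commutes with~\(q\). If \(q'\le q\) commutes
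with~\(b\), then \((b-c)q'=bq'\), so~\(q'\) commutes with \(b-c\) as well.

We choose finite rank projections \(q_1\le q_2\le\dotsb\), with~\(q_1\) of
rank at least~\(2\), and keep a finite list of self-adjoint elements. At
step~\(j\), add to the list the \(j\)th term of a fixed dense sequence of
self-adjoint elements of~\(B\). Choose~\(q_j\) so that each element of the
list can be corrected by less than~\(2^{-j}\) to commute with~\(q_j\), and
make these corrections. Then use transitivity to add finitely many
self-adjoint elements that commute with~\(q_j\) and whose compressions span
\(\End(q_j\mathcal H)\).

The successive corrections of each element converge. So the algebras
\[
D_j=\{b\in B:[b,q_l]=0\text{ for all }l\ge j\}
\]
have dense union, and compression is a surjective homomorphism
\(D_j\to\End(q_j\mathcal H)\). Put \(A=D_1\). Then~\(A\) is the preimage
in~\(D_j\) of the block diagonal algebra determined by
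\(q_1,\dots,q_{j-1}\). This block diagonal algebra is regular, and lifts of
its normalisers normalise~\(A\). So~\(A\) is regular in each~\(D_j\), and
hence in~\(B\). It differs from~\(B\) because it commutes with~\(q_1\), and
from~\(\C1\) because it maps onto \(\End(q_1\mathcal H)\).
\end{proof}

\end{document}
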